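\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\twoone}{\mathrm{II}_1}

\title[Compact groups acting ergodically on factors]
{Compact Groups and Ergodic Actions on the Hyperfinite $\twoone$ Factor}
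\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the compact groups acting ergodically on the hyperfinite
$\twoone$ factor form a complete analytic set. The question of which compact
groups have such an action therefore has no Borel answer, even for groups with
a pro-$5$ subgroup of index four. We also characterize the compact groups
whose ergodic actions are all of type~I, extending Wassermann's theorem for
$\SU(2)$. As applications, we obtain profinite groups that act ergodically on
the hyperfinite factor but never by an infinite tensor product of matrix
actions, and we describe the ergodic actions of compact $p$-adic analytic
groups.
\end{abstract}

\maketitle


\section{Introduction}

All compact groups in this paper are second countable, and actions are
continuous but not necessarily faithful. An action of a compact group $G$ on a
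von Neumann algebra $M$ is \emph{ergodic} if $M^G=\CC$. H{\o}egh-Krohn,
Landstad and St{\o}rmer \cite{HLS} proved that $M$ is then finite and
injective. The only infinite-dimensional factor that can occur is therefore
the hyperfinite $\twoone$ factor $R$. This raises two basic questions. Which
compact groups act ergodically on $R$? For which compact groups is every
ergodic action of type~I?

For abelian groups, both questions reduce to questions about alternating
bicharacters, by work of Albeverio--H{\o}egh-Krohn \cite{AH} and
Olesen--Pedersen--Takesaki \cite{OPT}. Landstad \cite{La} and Wassermann
\cite{W2} described the actions of full multiplicity by dual cocycles, and
Wassermann \cite{W3} showed that every ergodic action of $\SU(2)$ is of
type~I. We treat the class of all compact groups. Our main result shows that
the first question has no Borel answer, and it answers the second.

Let $\cG$ be the space of closed subgroups of $\UU:=\prod_{n\geq1}\mathrm U(n)$
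with the Vietoris topology. It is compact and metrizable, and it contains a
copy of every compact group. A \emph{tree} is a set of finite sequences of
natural numbers that is closed under initial segments. An \emph{irreducible
sequence} of a compact group is an infinite sequence $V_1,V_2,\dots$ of
projective unitary representations with $1<\dim V_n<\infty$, such that
$V_1\otimes\cdots\otimes V_n$ is irreducible for every $n$. We write $G^0$ for
the identity component of $G$.

\begin{theorem}[Main theorem]\label{thm:main}\leavevmode
\begin{enumerate}
  \item There is a continuous map $T\mapsto G_T$ from trees to $\cG$ such that
  each $G_T$ has an open normal pro-$5$ subgroup of index four, and
  \[
    G_T\text{ acts ergodically on }R
    \quad\Longleftrightarrow\quad
    T\text{ has an infinite branch}.
  \]
  \item The set of $G\in\cG$ that act ergodically on $R$ is complete analytic.
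  In particular, it is not Borel.
  \item Every ergodic action of a compact group $G$ is of type~I if and only
  if one of the following holds.
  \begin{enumerate}
    \item The group $G/G^0$ is finite, and $G^0$ is $\SU(2)$, $\SO(3)$, or the
    Pontryagin dual of a nonzero subgroup of $\QQ$.
    \item The group $G$ is profinite, and no closed subgroup of $G$ has an
    irreducible sequence.
  \end{enumerate}
\end{enumerate}
\end{theorem}

We collect the necessary tools in \S\ref{sec:prelim} and give the proof in
\S\ref{sec:proof}. Part~(1) rests on a commutant argument. The group $G_T$ has
an abelian normal subgroup $A_T$ whose quotient does not depend on $T$. For any
ergodic action of $G_T$ on $R$, we find a finite-dimensional subalgebra on whose
relative commutant $A_T$ is already ergodic. This gives an invariant
alternating form with finite radical on an infinite submodule of
$\widehat{A_T}$. The module $\widehat{A_T}$ has one summand for each node of
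$T$, and it is built so that such a form forces us from a node to one of its
descendants indefinitely.

Proving that a problem has no Borel solution by encoding trees is a standard
method. Foreman, Rudolph and Weiss \cite{FRW} used it for conjugacy of ergodic
transformations. In operator algebras, Gardella and Lupini \cite{GL} showed
that conjugacy of actions of property~(T) groups on UHF algebras is complete
analytic. Those results concern the comparison of two actions, while Part~(2)
concerns the existence of one. It does not decide the first question for an
individual Lie group such as $\SU(3)$.

Section~\ref{sec:applications} has three applications. First, no $G_T$ has an
irreducible sequence. Thus a profinite group can act ergodically on $R$ without
having any ergodic action of product type. Second, the existence of ergodic
actions on simple $C^*$-algebras also has no Borel criterion. Third, for
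pro-$p$ groups both questions reduce to finite generation, so the groups in
Part~(1) cannot be taken to be pro-$p$. This also describes the ergodic actions
of compact $p$-adic analytic groups.


\section{Preliminaries}\label{sec:prelim}

\subsection{Ergodic actions}

Let a compact group $G$ act ergodically on a von Neumann algebra $M$. We use
the following known results.
\begin{itemize}
  \item[(E1)] The invariant state is a faithful normal trace, $M$ is injective,
  and each irreducible representation $\pi$ of $G$ occurs in $M$ at most
  $\dim\pi$ times \cite{HLS}. Hence $M\cong R$ if $M$ is an
  infinite-dimensional factor \cite{Co}.
  \item[(E2)] There are a closed subgroup $H$ and an ergodic action of $H$ on a
  factor $M_0$ such that $M\cong\Ind_H^GM_0$. Conversely, every such induced
  action is ergodic, with underlying algebra
  $L^\infty(G/H)\mathbin{\bar\otimes}M_0$ \cite{W1}.
  \item[(E3)] If $G=\SU(2)$, then $M$ is of type~I \cite{W3}.
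\end{itemize}
By (E1), the algebra $M^N$ is finite-dimensional for every open normal subgroup
$N$. If $G$ is profinite, the union of these algebras is weakly dense in $M$.

We call $G$ \emph{tame} if all its ergodic actions are of type~I. By (E1) and
(E2), this holds precisely when no closed subgroup of $G$ acts ergodically on
$R$. Closed subgroups and quotients of tame groups are therefore tame.

\begin{lemma}\label{lem:open}
A compact group with a tame open subgroup is tame.
\end{lemma}

\begin{proof}
We may assume that the tame open subgroup $N$ is normal. Suppose that a closed
subgroup $H$ acts ergodically on $R$. Let $e$ be a minimal projection of the
finite-dimensional algebra $R^{H\cap N}$. Then $H\cap N$ acts ergodically on
the $\twoone$ factor $eRe$, which contradicts the tameness of $N$.
\end{proof}


\subsection{Abelian normal subgroups}

The next lemma is an equivariant form of the abelian theory in \cite{AH,OPT}.
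The \emph{radical} of an alternating bicharacter is the subgroup of elements
that pair trivially with every element.

\begin{lemma}\label{lem:abelian}
Let $A$ be a closed abelian normal subgroup of a compact group $G$.
\begin{enumerate}
  \item Suppose that $G$ acts on a von Neumann algebra $Q$ and that $Q^A=\CC$.
  Then there are a $G$-invariant subgroup $\Lambda\subseteq\widehat A$ and a
  $G$-invariant alternating bicharacter on $\Lambda$ with the following
  properties. The group $\Lambda$ has order $\dim Q$, possibly infinite, and
  the radical has order at most $\dim Z(Q)$.
  \item Suppose that $G=A\rtimes F$. Let $\Lambda\subseteq\widehat A$ be an
  infinite $F$-invariant subgroup. Let $\kappa$ be an $F$-invariant bicharacter
  on $\Lambda$ such that $\kappa(\lambda,\mu)\kappa(\mu,\lambda)^{-1}$ has
  trivial radical. Then $G$ acts ergodically on $R$.
\end{enumerate}
\end{lemma}

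\begin{proof}
For (1), let $Q_\lambda$ be the eigenspace of $\lambda\in\widehat A$. If
$u,v\in Q_\lambda$, then $u^*v$ and $vu^*$ are scalars. Each nonzero
$Q_\lambda$ is thus spanned by a unitary $u_\lambda$. The characters that occur
form a subgroup $\Lambda$, and the $u_\lambda$ are linearly independent with
dense span. The scalars $u_\lambda u_\mu u_\lambda^*u_\mu^*$ define an
alternating bicharacter. It is invariant because $g\in G$ maps $Q_\lambda$ onto
$Q_{g\lambda}$. If $\lambda$ is in the radical, then $u_\lambda$ is central.

For (2), consider the twisted group von Neumann algebra of $\Lambda$, with
$u_\lambda u_\mu=\kappa(\lambda,\mu)u_{\lambda+\mu}$. The Fourier coefficients
of a central element are supported on the radical, so this algebra is an
infinite-dimensional factor. The formulas
\[
  a\cdot u_\lambda=\lambda(a)u_\lambda,
  \qquad
  f\cdot u_\lambda=u_{f\lambda}
  \qquad(a\in A,\ f\in F)
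\]
define a continuous action of $G$. Its restriction to $A$ is ergodic, so the
factor is $R$ by (E1).
\end{proof}


\subsection{Relative commutants and Frattini subgroups}

For a pro-$p$ group $P$, let $\Phi(P)$ be the closed subgroup generated by the
commutators and the $p$-th powers. It is open if and only if $P$ is
topologically finitely generated \cite[Chapter~1]{DDMS}.

\begin{lemma}\label{lem:commutant}
Let a profinite group $G$ act ergodically on $R$, and let $N$ be an open normal
subgroup. Then $R$ has a $G$-invariant infinite-dimensional von Neumann
subalgebra $Q$ such that $Q^N=\CC$ and $Z(Q)$ is finite-dimensional.
\end{lemma}

\begin{proof}
Choose open normal subgroups $U_1\supseteq U_2\supseteq\cdots$ with trivial
intersection, and set $D_n:=R^{U_n}$. The subspaces $R^N\cap D_n'$ decrease,
and their intersection is $R^N\cap Z(R)=\CC$. Since $R^N$ is
finite-dimensional, we have $R^N\cap D_n'=\CC$ for some $n$. Take
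$Q:=R\cap D_n'$. As the relative commutant of a finite-dimensional subalgebra
in a $\twoone$ factor, it is a finite direct sum of $\twoone$ factors.
\end{proof}

\begin{lemma}\label{lem:frattini}
Let a pro-$p$ group $P$ act on a von Neumann algebra $D$. If
$D^{\Phi(P)}=\CC$, then $D=\CC$.
\end{lemma}

\begin{proof}
The action is ergodic. If $D\neq\CC$, then $D^U\neq\CC$ for some open normal
subgroup $U$. The group $P$ permutes the minimal central projections of $D^U$
transitively. Hence
\[
  \dim D^U=[P:H](\dim V)^2,
\]
where $H$ is the stabilizer of one of these projections and $V$ is an
irreducible projective representation of $H/U$. The degree of $V$ divides
$|H/U|$, so $\dim D^U$ is a power of $p$ greater than one.

Decompose $D^U$ as a representation of $P/U$. The constituents of degree
greater than one have degree divisible by $p$, and the trivial representation
occurs once. So some nontrivial linear character occurs. A corresponding
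eigenvector is a nonzero multiple of a unitary, by ergodicity. A suitable power
of it is an eigenvector for a character of order $p$. This power is fixed by
$\Phi(P)$ and is not a scalar, a contradiction.
\end{proof}

\begin{lemma}\label{lem:reduction}
Let $G$ be a profinite group with a closed abelian normal subgroup $A$. Suppose
that $G/A$ has an open normal subgroup $P$ that is a topologically finitely
generated pro-$p$ group.
\begin{enumerate}
  \item There is an open normal subgroup $N$ of $G$ such that, for every action
  of $G$ on a von Neumann algebra $Q$, the equality $Q^N=\CC$ implies
  $Q^A=\CC$.
  \item If $G$ acts ergodically on $R$, then some infinite $G$-invariant
  subgroup of $\widehat A$ has a $G$-invariant alternating bicharacter with
  finite radical.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the preimage of $\Phi(P)$ in $G$. The group $P$ acts on $Q^A$, and
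$(Q^A)^{\Phi(P)}=Q^N$. Thus (1) follows from Lemma~\ref{lem:frattini}. For (2),
apply Lemma~\ref{lem:commutant} with this $N$, and then
Lemma~\ref{lem:abelian}(1) to the resulting algebra $Q$.
\end{proof}


\subsection{Trees and analytic sets}

Write $\NN^{<\NN}$ for the set of finite sequences of natural numbers. If $s$
is nonempty, then $s^-$ denotes $s$ with its last entry removed. The trees form
a closed subset of $\{0,1\}^{\NN^{<\NN}}$. An \emph{infinite branch} of a tree
$T$ is a sequence $s_0=\varnothing,s_1,s_2,\dots$ in $T$ with $s_{n+1}^-=s_n$.

A subset of a Polish space is \emph{analytic} if it is a continuous image of a
Polish space. It is \emph{complete analytic} if, in addition, every analytic
subset of a zero-dimensional Polish space is its preimage under some continuous
map. Such a set is not Borel. The set of trees with an infinite branch is
complete analytic \cite[Theorem~27.1]{Ke}.


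\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}(1)}

Let $P$ be the free pro-$5$ group on generators $g_x,g_y,g_z$. Set
\[
  F:=P\rtimes\langle\sigma\rangle,
\]
where $\sigma$ has order four, commutes with $g_x$ and $g_y$, and conjugates
$g_z$ to $g_z^{-1}$. In this subsection, a \emph{module} is a discrete
$\FF_5$-vector space with a continuous linear action of $F$.

For $a\in\{x,y,z\}$, the element $g_a$ acts locally unipotently on any module.
The operator $Y_a:=(g_a-1)(g_a+1)^{-1}$ is therefore defined and locally
nilpotent. It preserves submodules, and
\begin{equation}\label{eq:cayley}
  g_a=(1+Y_a)(1-Y_a)^{-1}.
\end{equation}
For a bilinear pairing $\beta$ between two modules, we have
\[
  \beta\bigl((1+Y_a)u,(1+Y_a)v\bigr)-\beta\bigl((1-Y_a)u,(1-Y_a)v\bigr)
  =2\bigl(\beta(Y_au,v)+\beta(u,Y_av)\bigr).
\]
Hence $\beta$ is $F$-invariant if and only if
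\begin{equation}\label{eq:invariance}
  \beta(\sigma u,\sigma v)=\beta(u,v),
  \qquad
  \beta(Y_au,v)=-\beta(u,Y_av)\quad(a=x,y,z).
\end{equation}
For a word $m=m_1\cdots m_r$ in the letters $x,y,z$, let $\overline m$ be the
reversed word and put $Y_m:=Y_{m_r}\cdots Y_{m_1}$. An invariant pairing
satisfies
\begin{equation}\label{eq:adjoint}
  \beta(Y_mu,v)=(-1)^r\beta(u,Y_{\overline m}v).
\end{equation}

We use uniserial string modules, as in \cite{BR}. Let $w=w_1\cdots w_k$ be a
word in which $z$ occurs exactly once, say $w_j=z$. Let $E(w)$ have basis
$e_0,\dots,e_k$ over $\FF_5$, and define
\[
  Y_ae_i=
  \begin{cases}
    e_{i+1}&\text{if }i<k\text{ and }w_{i+1}=a,\\
    0&\text{otherwise},
  \end{cases}
  \qquad
  \sigma e_i=
  \begin{cases}
    3e_i&\text{if }i<j,\\
    2e_i&\text{if }i\geq j.
  \end{cases}
\]
The operators \eqref{eq:cayley} are unitriangular, so they define an action of
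$P$. The operator $\sigma$ has order four and commutes with $Y_x$ and $Y_y$.
Since $3=-2$ in $\FF_5$, it anticommutes with $Y_z$, and so it conjugates $g_z$
to $g_z^{-1}$. Thus $E(w)$ is a module. For a word $m$ of length $r$, we have
\begin{equation}\label{eq:word-action}
  Y_me_i=
  \begin{cases}
    e_{i+r}&\text{if }i+r\leq k\text{ and }w_{i+1}\cdots w_{i+r}=m,\\
    0&\text{otherwise}.
  \end{cases}
\end{equation}

\begin{lemma}\label{lem:pairing}
Let $w'=\overline w\,c$, where $c$ is a word in $x$ and $y$. Then there is an
invariant pairing $E(w)\times E(w')\to\FF_5$ with zero left kernel.
\end{lemma}

\begin{proof}
Denote the basis of $E(w')$ by $f_0,f_1,\dots$, and set
\[
  \beta(e_i,f_l):=(-1)^i\delta_{i+l,k}.
\]
The left kernel is zero. For $1\leq i\leq k$, both $\beta(Y_ae_{i-1},f_l)$ and
$\beta(e_{i-1},Y_af_l)$ vanish unless $l=k-i$. Suppose that $l=k-i$. Then
$w'_{l+1}=w_i$, so the two values are $(-1)^i$ and $(-1)^{i-1}$ if $w_i=a$, and
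both are zero otherwise. Also, $\beta(Y_ae_k,f_l)=0=\beta(e_k,Y_af_l)$. This
proves the second condition in \eqref{eq:invariance}.

The letter $z$ has position $k+1-j$ in $w'$. Hence $\sigma$ acts by $2$ on one
of $e_i,f_{k-i}$ and by $3$ on the other. Since $2\cdot3=1$ in $\FF_5$, the
first condition holds as well.
\end{proof}

We now attach a word to each $s\in\NN^{<\NN}$. Fix an injection
$\nu:\NN^{<\NN}\to\NN$, and put $c_s:=x^{\nu(s)}y$. Let $d_s:=c_s$ if $s$ has
length at most one, and let $d_s:=d_{(s^-)^-}\,c_s$ otherwise. We interpret
$d_{\varnothing^-}$ as the empty word and define
\[
  w(s):=\overline{d_{s^-}}\;z\;d_s,
  \qquad
  E_s:=E(w(s)).
\]

\begin{lemma}\label{lem:words}
Let $r,s,t\in\NN^{<\NN}$.
\begin{enumerate}
  \item If $t^-=s$, then $w(t)=\overline{w(s)}\,c_t$.
  \item If $\overline{d_t}\,z$ occurs as a block of consecutive letters in
  $w(r)$, then $t$ is a proper initial segment of $r$.
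\end{enumerate}
\end{lemma}

\begin{proof}
In (1), we have $d_t=d_{s^-}c_t$, so
$w(t)=\overline{d_s}\,z\,d_{s^-}c_t=\overline{w(s)}\,c_t$.

In (2), the word $w(r)$ contains only one $z$, so $d_t$ is a prefix of
$d_{r^-}$. In particular, $r\neq\varnothing$. Cut $d_{r^-}$ after each letter
$y$. The resulting pieces are words $c_q$ with $q$ an initial segment of $r^-$.
The word $d_t$ is cut in the same way, and its last piece is $c_t$. Thus
$c_t=c_q$ for one such $q$, and $t=q$ because $\nu$ is injective.
\end{proof}

For a tree $T$, define
\[
  \Gamma_T:=\bigoplus_{s\in T}E_s,
  \qquad
  A_T:=\widehat{\Gamma_T}=\prod_{s\in T}\widehat{E_s},
  \qquad
  G_T:=A_T\rtimes F.
\]
The subgroup $A_T\rtimes P$ is pro-$5$, normal, and of index four. Each $G_T$
is a closed subgroup of $G_{\NN^{<\NN}}$, which we embed in $\UU$ once and for
all. If two trees agree on a finite set $S\subseteq\NN^{<\NN}$, then their
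groups have the same image in $(\prod_{s\in S}\widehat{E_s})\rtimes F$. Hence
$T\mapsto G_T$ is continuous.

Every submodule $\Lambda\subseteq\Gamma_T$ is the sum of the eigenspaces
$\Lambda_2$ and $\Lambda_3$ of $\sigma$. Both are isotropic for any invariant
form on $\Lambda$, since $2^2=3^2\neq1$ in $\FF_5$. Let $S(\Lambda)$ be the set
of $s\in T$ such that $\Lambda_3$ has nonzero projection to $E_s$. The
following lemma is the key step. It does not require $\Lambda$ to be a sum of
some of the $E_s$.

\begin{lemma}\label{lem:descendant}
Let $\Lambda\subseteq\Gamma_T$ be a submodule with an invariant alternating
form $\omega$. Let $T_0\subseteq T$ be a tree, possibly empty, such that the
radical of $\omega$ lies in $\Gamma_{T_0}$. Then every element of
$S(\Lambda)\setminus T_0$ is a proper initial segment of another element of
$S(\Lambda)\setminus T_0$.
\end{lemma}

\begin{proof}
Let $t\in S(\Lambda)\setminus T_0$, and write $w(t)=w_1\cdots w_k$ with
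$w_j=z$. Choose $u\in\Lambda_3$ with nonzero component in $E_t$. This component
has a nonzero coefficient at some $e_i$ with $i<j$. Set
\[
  m:=w_{i+1}\cdots w_k.
\]
The word $m$ ends with $z\,d_t$. Since it contains $z$, it occurs only once in
$w(t)$. By \eqref{eq:word-action}, the operator $Y_m$ sends $e_i$ to $e_k$ and
kills the other basis vectors of $E_t$. So $Y_mu$ has a nonzero component in
$E_t$, and it does not lie in the radical.

As $Y_m$ anticommutes with $\sigma$, we have $Y_mu\in\Lambda_2$. There is
therefore a $v\in\Lambda_3$ with $\omega(Y_mu,v)\neq0$. Equation
\eqref{eq:adjoint} gives $Y_{\overline m}v\neq0$. Choose $r\in T$ such that
$Y_{\overline m}$ does not kill the component of $v$ in $E_r$. Then
$r\in S(\Lambda)$, and $\overline m$ occurs in $w(r)$ by
\eqref{eq:word-action}. The word $\overline m$ begins with
$\overline{d_t}\,z$, so $t$ is a proper initial segment of $r$ by
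Lemma~\ref{lem:words}(2). Finally, $r\notin T_0$ because $t\notin T_0$ and
$T_0$ is a tree.
\end{proof}

Suppose that $G_T$ acts ergodically on $R$. We apply
Lemma~\ref{lem:reduction}(2) with $A=A_T$. A bicharacter on a subgroup of
$\Gamma_T$ takes values in the fifth roots of unity. We thus obtain an infinite
submodule $\Lambda\subseteq\Gamma_T$ and an invariant alternating form
$\omega:\Lambda\times\Lambda\to\FF_5$ with finite radical.

The set $S(\Lambda)$ is infinite. Otherwise $\Lambda_3$ would be finite, and
its orthogonal complement in $\Lambda_2$ would be an infinite subspace of the
radical. Choose a finite tree $T_0\subseteq T$ such that $\Gamma_{T_0}$
contains the radical. Then $S(\Lambda)\setminus T_0$ is nonempty. Repeated use
of Lemma~\ref{lem:descendant} gives an infinite strictly increasing chain in
$T$, whose initial segments form an infinite branch.

Conversely, let $s_0,s_1,\dots$ be an infinite branch of $T$.
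Lemmas~\ref{lem:pairing} and~\ref{lem:words}(1) provide invariant pairings
$\beta_n:E_{s_n}\times E_{s_{n+1}}\to\FF_5$ with zero left kernel. On
$\Lambda:=\bigoplus_nE_{s_n}$, define the invariant alternating form
\begin{equation}\label{eq:branch-form}
  \omega(u,v):=
  \sum_{n\geq0}\bigl(\beta_n(u_n,v_{n+1})-\beta_n(v_n,u_{n+1})\bigr).
\end{equation}
Let $u\neq0$, and let $n$ be the largest index with $u_n\neq0$. For
$v\in E_{s_{n+1}}$, we have $\omega(u,v)=\beta_n(u_n,v)$, and this is nonzero
for some $v$. So $\omega$ is nondegenerate. Set
$\kappa:=\exp(2\pi\sqrt{-1}\,\omega/5)$. Its commutator bicharacter is
$\kappa^2$, which has trivial radical. By Lemma~\ref{lem:abelian}(2), the group
$G_T$ acts ergodically on $R$. \qed


\subsection{Proof of Theorem~\ref{thm:main}(2)}

In view of Part~(1), it remains to show that the set in question is analytic.
Let $\tau$ be the trace of $R$. The group $\Aut(R)$ is Polish for pointwise
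convergence in the trace norm $\|\cdot\|_2$. The compact subgroups of
$\UU\times\Aut(R)$ form a Polish space in the Vietoris topology. Fix a
compatible metric $\rho$ on $\Aut(R)$ and a $\|\cdot\|_2$-dense sequence
$(a_j)$ in the unit ball of $R$. Let $\mathcal X$ be the set of compact
subgroups $K$ satisfying the following conditions.
\begin{enumerate}
  \item[(i)] For every $n\geq1$, the set $K$ is disjoint from the closed set
  $\{1\}\times\{\alpha:\rho(\alpha,\mathrm{id})\geq1/n\}$.
  \item[(ii)] For all $j,n\geq1$, there are $l\geq1$ and
  $(h_1,\alpha_1),\dots,(h_l,\alpha_l)\in K$ such that
  \[
    \Bigl\|\frac1l\sum_{i=1}^l\alpha_i(a_j)-\tau(a_j)1\Bigr\|_2<\frac1n.
  \]
\end{enumerate}
For fixed $j$ and $n$, both conditions are open. Hence $\mathcal X$ is a
$G_\delta$ set, and so it is Polish.

Condition (i) says that the first projection is injective on $K$. By
compactness, this means that $K$ is the graph of a continuous action of its
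image $G\in\cG$. The element of least norm in the closed convex hull of the
orbit of $a_j$ is the conditional expectation of $a_j$ onto $R^G$. Thus (ii)
holds if this action is ergodic. Conversely, the conditional expectation is
constant on that convex hull, so (ii) forces it to equal $\tau$ on every $a_j$,
and the action is ergodic.

The groups in $\cG$ that act ergodically on $R$ are therefore the image of
$\mathcal X$ under the continuous map induced by the first projection. \qed


\subsection{Proof of Theorem~\ref{thm:main}(3)}

We begin with profinite groups. The next lemma is a form of Clifford's
reduction to an inertia subgroup.

\begin{lemma}\label{lem:split}
Let a profinite group $H$ act on a $\twoone$ factor $M$, and let $N$ be an open
normal subgroup with $M^N=\CC$. Then there exist
\begin{itemize}
  \item an open subgroup $H_1$ with $H_1N=H$, and an open normal subgroup $N_1$
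  of $H_1$ contained in $N$;
  \item a finite-dimensional projective representation $V$ of $H_1/N_1$, with
  $\dim V>1$, on which $H_1\cap N$ acts irreducibly;
  \item an action of $H_1$ on a $\twoone$ factor $M_1$ with $M_1^{N_1}=\CC$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an open normal subgroup $N_1$ of $H$, contained in $N$, such that the
finite-dimensional algebra $D:=M^{N_1}$ is noncommutative. Let $e$ be a minimal
central projection of $D$ such that $De\cong\End(V)$ with $\dim V>1$, and let
$H_1$ be its stabilizer. Since $N$ is ergodic, it permutes the minimal central
projections of $D$ transitively. Hence $H_1N=H$.

If $a\in De$ is fixed by $H_1\cap N$, then the sum of its translates over
$N/(H_1\cap N)$ is fixed by $N$. This sum is a scalar, so $a\in\CC e$. Thus
$H_1\cap N$ acts irreducibly on $V$.

Finally, let $M_1$ be the relative commutant of $De$ in $eMe$. It is an
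$H_1$-invariant $\twoone$ factor, and $M_1^{N_1}=M_1\cap De=\CC e$.
\end{proof}

\begin{lemma}\label{lem:profinite}
A profinite group is tame if and only if none of its closed subgroups has an
irreducible sequence.
\end{lemma}

\begin{proof}
A group with an irreducible sequence $(V_n)$ acts ergodically on the tracial
infinite tensor product of the algebras $\End(V_n)$, which is $R$. This proves
one implication.

For the other, suppose that a closed subgroup $H_0$ acts ergodically on $R$.
Put $N_0:=H_0$, and iterate Lemma~\ref{lem:split} to obtain $H_n$, $N_n$ and
$V_n$ for all $n\geq1$. We have
\[
  N_n\subseteq N_{n-1},
  \qquad
  H_nN_{n-1}=H_{n-1}.
\]
Induction on $l$ gives $H_lN_n=H_n$ for all $l\geq n$. Set $H:=\bigcap_lH_l$.
By compactness, $HN_n=H_n$, and consequently
\[
  (H\cap N_{n-1})N_n=H_n\cap N_{n-1}.
\]
So $H\cap N_{n-1}$ acts irreducibly on $V_n$. It acts trivially on $\End(V_i)$
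for $i<n$. An $H$-fixed element of $\End(V_1)\otimes\cdots\otimes\End(V_n)$
therefore lies in $\End(V_1)\otimes\cdots\otimes\End(V_{n-1})\otimes1$. By
induction on $n$, it is a scalar. Hence $(V_n)$ is an irreducible sequence
of $H$.
\end{proof}

We need one family of non-tame groups for the remaining case.

\begin{lemma}\label{lem:circle}
If $K$ is an infinite profinite group, then $\TT\times K$ is not tame.
\end{lemma}

\begin{proof}
Every infinite compact group has an infinite abelian subgroup \cite{Ze}, so we
may assume that $K$ is abelian. The infinite torsion group $\widehat K$
contains a subgroup $\Delta$ of one of three kinds: an infinite direct sum of
copies of $\ZZ/p$, a Pr\"ufer group, or a direct sum of groups $\ZZ/p$ over
infinitely many distinct primes. Indeed, either the socle of $\widehat K$ is
infinite, or $\widehat K$ is a finite direct sum of finite cyclic groups and
Pr\"ufer groups.

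In the first case, $K$ maps onto $\prod_{n\geq1}(\ZZ/p)^2$. The
$p$-dimensional irreducible projective representations of the factors form an
irreducible sequence. In the other two cases, $\Delta$ has unbounded exponent
and admits an embedding $\iota:\Delta\to\TT$. Then
Lemma~\ref{lem:abelian}(2), with $F$ trivial, applies to
\[
  \Lambda:=\ZZ\oplus\Delta,
  \qquad
  \kappa\bigl((l,\delta),(l',\delta')\bigr):=\iota(\delta')^l.
  \qedhere
\]
\end{proof}

We now prove Part~(3). By Lemma~\ref{lem:profinite}, we may assume that
$G^0\neq1$.

The groups $\SU(2)$ and $\SO(3)$ are tame by (E3). A subgroup of $\QQ$ is
locally cyclic, so all its alternating bicharacters are trivial. The proof of
Lemma~\ref{lem:abelian}(1) shows that its dual acts ergodically only on
commutative algebras. By Lemma~\ref{lem:open}, every group in (a) is tame.

Conversely, suppose that $G$ is tame. The torus $\TT^2$ acts ergodically on the
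irrational rotation factor. Hence every nontrivial Lie quotient of $G^0$ has
rank one, and so it is $\TT$, $\SU(2)$ or $\SO(3)$. The group $G^0$ is the
inverse limit of a sequence of such quotients. If one of them is nonabelian,
the sequence stabilizes and $G^0$ is $\SU(2)$ or $\SO(3)$. Otherwise,
$\widehat{G^0}$ is an increasing union of infinite cyclic groups, and hence a
nonzero subgroup of $\QQ$.

Assume that $G/G^0$ is infinite. We construct a tame group $H$ with a central
circle $\TT$ such that $H/\TT$ is infinite and profinite.
\begin{itemize}
  \item If $G^0$ is abelian, then $G$ acts on $\widehat{G^0}\subseteq\QQ$ with
  finite orbits, and hence by $\pm1$. The centralizer of $G^0$ thus has index
  at most two. Let $H$ be its quotient by the annihilator in $G^0$ of an
  infinite cyclic subgroup of $\widehat{G^0}$.
  \item If $G^0$ is $\SU(2)$ or $\SO(3)$, then all its automorphisms are inner.
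  Thus $G=G^0C$, where $C$ is the centralizer of $G^0$. Let $\TT$ be a maximal
  torus of $G^0$, and put $H:=\TT C$. Then
  $H/\TT\cong C/Z(G^0)\cong G/G^0$.
\end{itemize}
Choose a finite-dimensional representation of $H$ that is faithful on $\TT$,
and let $K$ be its kernel. The group $H/\TT K$ is both Lie and profinite, so it
is finite. Therefore $K$ is infinite and profinite, and $H$ contains
$\TT\times K$. This contradicts Lemma~\ref{lem:circle}. Hence $G/G^0$ is
finite, and (a) holds. \qed


\section{Applications}\label{sec:applications}

\subsection{Actions that are not of product type}

By the proof of Lemma~\ref{lem:profinite}, a profinite group that acts
ergodically on $R$ has a closed subgroup with an irreducible sequence. The
passage to a subgroup cannot be avoided.

\begin{corollary}\label{cor:no-product}
No group $G_T$ has an irreducible sequence. In particular, there is a profinite
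group that acts ergodically on $R$ but has no ergodic action that is an infinite
tensor product of actions on matrix algebras of size greater than one.
\end{corollary}

\begin{proof}
Suppose that $(V_n)$ is an irreducible sequence of $G_T$. Take $N$ as in
Lemma~\ref{lem:reduction}(1), with $A=A_T$. The $N$-fixed algebra of the
product action is finite-dimensional, and it contains every finite tensor
product of the algebras $\End(V_n)^N$. Hence $\End(V_n)^N=\CC$ for some $n$,
and $A_T$ acts ergodically on this matrix algebra.

Lemma~\ref{lem:abelian}(1) now gives a nonzero finite submodule
$\Lambda\subseteq\Gamma_T$ with a nondegenerate invariant alternating form.
Since $\Lambda_2$ is isotropic, $\Lambda_3$ is nonzero. So $S(\Lambda)$ is
finite and nonempty, contrary to Lemma~\ref{lem:descendant} with
$T_0=\varnothing$. For the last assertion, take any tree with an infinite
branch.
\end{proof}


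\subsection{Simple \texorpdfstring{$C^*$}{C*}-algebras}

\begin{corollary}\label{cor:cstar}
For a tree $T$, the following conditions are equivalent.
\begin{enumerate}
  \item $T$ has an infinite branch.
  \item $G_T$ acts ergodically on the UHF algebra $M_{5^\infty}$.
  \item $G_T$ acts ergodically on an infinite-dimensional simple unital
  $C^*$-algebra.
\end{enumerate}
In particular, neither \textup{(2)} nor \textup{(3)} is a Borel condition on
groups in $\cG$.
\end{corollary}

\begin{proof}
Suppose that (1) holds. The form \eqref{eq:branch-form} is nondegenerate on a
space of countably infinite dimension, so it has a symplectic basis. The
twisted group $C^*$-algebra is therefore $M_{5^\infty}$, and the formulas in
Lemma~\ref{lem:abelian}(2) give (2). Clearly (2) implies (3).

Let $B$ be an algebra as in (3). Its invariant state is faithful. Let $M$ be
the weak closure of $B$ in the associated representation. The action extends to
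an ergodic action on $M$. Each isotypic component of $M$ is finite-dimensional
by (E1), so it equals the corresponding component of $B$. The center of $M$ is
the closed span of its isotypic components, and these lie in $Z(B)=\CC$. Hence
$M\cong R$, and Theorem~\ref{thm:main}(1) gives (1).
\end{proof}


\subsection{Pro-\texorpdfstring{$p$}{p} groups and analytic groups}

\begin{corollary}\label{cor:pro-p}
A pro-$p$ group $P$ is tame if and only if all its closed subgroups are
topologically finitely generated. It acts ergodically on $R$ if and only if it
is not topologically finitely generated.
\end{corollary}

\begin{proof}
The first assertion follows from the second. If $P$ is topologically finitely
generated, then Lemma~\ref{lem:reduction}(2) with $A=1$ excludes an ergodic
action on $R$. Otherwise, $P/\Phi(P)\cong\prod_{n\geq1}(\ZZ/p)^2$, and this
group has an irreducible sequence.
\end{proof}

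\begin{remark}
Topological finite generation is a Borel condition on $\cG$. The groups in
Theorem~\ref{thm:main}(1) therefore cannot be replaced by pro-$p$ groups.
\end{remark}

An ergodic action has \emph{full multiplicity} if every irreducible
representation $\pi$ occurs exactly $\dim\pi$ times. These actions correspond
to the cohomology classes of unitary dual $2$-cocycles \cite{La,W2}.

\begin{corollary}\label{cor:analytic}
Let $G$ be a compact $p$-adic analytic group. Every ergodic action of $G$ is
isomorphic to $\Ind_H^G\End(V)$ for a closed subgroup $H$ and an irreducible
projective representation $V$ of $H$. It has full multiplicity if and only if
$H$ is finite of order $(\dim V)^2$. In particular, if $G$ is torsion-free,
then translation on $L^\infty(G)$ is its only ergodic action of full
multiplicity.
\end{corollary}

\begin{proof}
The group $G$ has an open pro-$p$ subgroup whose closed subgroups are all
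topologically finitely generated \cite[Chapter~8]{DDMS}. It is tame by
Corollary~\ref{cor:pro-p} and Lemma~\ref{lem:open}, so (E2) gives the first
assertion.

By Frobenius reciprocity, the multiplicity of $\pi$ in $\Ind_H^G\End(V)$ is
$\dim\operatorname{Hom}_H(\pi,\End(V))$. Every irreducible representation of
$H$ occurs in the restriction of some $\pi$, and its multiplicity in $\End(V)$
is at most its dimension by (E1). The induced action thus has full multiplicity
precisely when $\End(V)$ is the regular representation of $H$. By the same
bound, this is equivalent to $|H|=(\dim V)^2$.
\end{proof}


\end{document}
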